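\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\smin}{smin}
\DeclareMathOperator{\smax}{smax}
\DeclareMathOperator{\av}{av}

\begin{document}
\title[Phase transitions without flats]{Pressure gaps, phase transitions, and nonpositively curved manifolds without flats}
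\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed nonpositively curved manifold with Gromov hyperbolic fundamental group on which, for every nonpositively curved metric, the geometric potential has no pressure gap and has a phase transition. Every such metric has a closed geodesic that bounds a flat strip and along which the Jacobi operator vanishes. Thus the singular set cannot always be removed by changing the metric, even when there are no flats.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the topology of a manifold can force the pressure gap to fail, even when the fundamental group is hyperbolic.

For geodesic flows in nonpositive curvature, Burns, Climenhaga, Fisher, and Thompson \cite{BCFT} proved that a pressure gap gives a unique equilibrium state. Chen, Kao, and Park \cite{CKP} found a criterion for the gap near flat tori and flat strips of codimension 1, and showed that the geometric potential lies on the borderline of their criterion. Their manifolds are of two kinds. In dimension at least three the flat torus is detected by the fundamental group, so every nonpositively curved metric has singular geodesics. On a surface, the singular set and the phase transition disappear when the metric is replaced by a hyperbolic one. One might expect the second behavior whenever there are no flats. We show that this is false.

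\subsection*{Setting}
All metrics are $C^\infty$. Let $M$ be a closed manifold of nonpositive sectional curvature. Its fundamental group is Gromov hyperbolic exactly when $\widetilde M$ contains no flat plane, and in that case $M$ has rank 1.

The \emph{singular set} $\Sing\subset T^1M$ consists of the vectors whose geodesics carry a nonzero parallel orthogonal Jacobi field. A potential $\varphi$ has a \emph{pressure gap} if $P(\Sing,\varphi)<P(\varphi)$. It has a \emph{phase transition} at $q_0$ if $q\mapsto P(q\varphi)$ is not differentiable there. The \emph{geometric potential} $\varphi^u$ is minus the rate of volume expansion along the unstable bundle. We call a geodesic $\gamma$ \emph{totally flat} if every plane containing $\dot\gamma$ has zero curvature. Equivalently, the Jacobi operator $\mathcal K(\dot\gamma)=\mathrm{Rm}(\cdot,\dot\gamma)\dot\gamma$ vanishes.

\subsection*{Results for pressure gaps}

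\begin{thmx}[Forced phase transition]\label{A}
There is a closed manifold $M$ with Gromov hyperbolic fundamental group that admits metrics of nonpositive curvature, and such that for \emph{every} such metric
\[
P(\Sing,q\varphi^u)=P(q\varphi^u)=0\qquad\text{for all }q\ge1,
\]
and $\varphi^u$ has a phase transition at $q=1$.
\end{thmx}

\subsection*{Results for the singular set}
Theorem \ref{A} follows from a geometric statement.

\begin{thmx}[Forced flat geodesic]\label{B}
There is a closed nonpositively curved manifold $M$ with Gromov hyperbolic fundamental group with the following property. Every closed nonpositively curved manifold homotopy equivalent to $M$ contains a totally flat closed geodesic whose lifts bound flat strips.
\end{thmx}

\begin{cor*}
For every nonpositively curved metric on $M$, the singular set is nonempty and the geodesic flow is not expansive, hence not Anosov. No such metric has negative Ricci curvature, and none is real analytic.
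\end{cor*}

\begin{rem}
In particular $M$ is a visibility manifold \cite{EO,Eb72} with no metric of negative curvature. Theorem \ref{B} says much more, since a nonpositively curved metric can have open flat regions and still have an Anosov geodesic flow \cite{Eb73}.
\end{rem}

The dimension of $M$ is $16m+1$ for a large integer $m$, which we do not estimate.

\begin{question*}
What is the least dimension in which Theorem \ref{A} holds?
\end{question*}

\subsection*{The example}
We build a finite 2-complex $K$ with hyperbolic fundamental group out of flat triangles in the rank 2 symmetric space of $SO(2,n)$, which has dimension $2n$. Its links lie in the equality case of a spectral inequality. As a result, a harmonic map from $K$ to a nonpositively curved manifold is linear at the two main vertices.

Two isomorphic subgraphs of $K$ are then automatically harmonic as well. We join them by a product cylinder, whose image must be flat. The subgraphs span $2n$ directions at each vertex, all orthogonal to the cylinder direction. In dimension $2n+1$ the cylinder direction therefore closes up to a totally flat geodesic. The other half of the work is to realize this complex in a closed nonpositively curved manifold of exactly that dimension, without creating flats.

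\subsection*{Historical remarks}
The phase transition at $q=1$ on surfaces with nonempty singular set is studied in \cite{BG,BCFT,BBFS}. On graph manifolds, totally flat geodesics are forced by product regions \cite{Sch}, and these regions contain flats. Constantine, Lafont, McReynolds, and Thompson \cite{CLMT} constructed particular rank 1 metrics with flat tubes around closed geodesics. We know of no earlier example without flats in which the singular set cannot be removed.

Spectral inequalities on links go back to Garland \cite{Gar} and \.Zuk \cite{Zuk}. Wang \cite{Wang} and Izeki and Nayatani \cite{IN} combined them with harmonic maps to prove fixed point theorems. We use the equality case of their method. The random sampling in Section \ref{s:vec} follows an idea of Alon and Roichman \cite{AR}. The role of two-convex boundaries in nonpositive curvature appears in the work of Alexander, Berg, and Bishop \cite{ABB}, and extensions across convex boundaries appear in \cite{CEG}. To close up the manifold we use Ontaneda's Riemannian hyperbolization \cite{Ont}.

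\subsection*{Outline of the paper}
Section \ref{s:pre} collects background. Section \ref{s:vec} constructs the links. Section \ref{s:rig} defines the complex and proves its rigidity. Section \ref{s:ext} extends metrics across two-convex boundaries, and Section \ref{s:thick} thickens $K$ to a manifold. Section \ref{s:proof} adds the last dimension and proves the main results.

\section{Preliminaries}\label{s:pre}

\subsection{Geometry of nonpositively curved manifolds}
In a Hadamard manifold,
\begin{equation}\label{e:cos}
d(y,z)\ge|\log_xy-\log_xz|.
\end{equation}
A group acting geometrically on a proper CAT(0) space is hyperbolic if and only if the space has no flat plane \cite[III.H.1.5]{BH}. This applies to the universal cover of a compact nonpositively curved manifold with convex boundary. For smooth functions, \emph{strictly convex} means that the Hessian is positive definite.

We write $\smax$ for the regularized maximum with parameter $1/100$ \cite[I.5.18]{Dem}. It is smooth, convex, symmetric and nondecreasing, and it commutes with adding a constant. It exceeds the maximum by an amount in $[0,1/100]$, and it ignores any argument that is more than $1/50$ below the maximum. Put $\smin(a_i)=-\smax(-a_i)$. The Hessian of $\smin(F_1,F_2)$ is a convex combination of the two Hessians, minus a nonnegative multiple of $(dF_1-dF_2)^2$.

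We also use Riemannian convolution \cite{GW}. Suppose $h$ is Lipschitz and $h''\ge c$, in the distributional sense, along unit speed geodesics in an open set. On compact subsets, $h$ is then a uniform limit of smooth functions with Hessian at least $c-o(1)$ and almost the same Lipschitz constant. The convergence is $C^2$ where $h$ is smooth, and the procedure commutes with isometries.

The boundary of a $d$-dimensional domain is \emph{two-convex} if its second fundamental form $\II$ has at least $d-2$ positive eigenvalues at every point. Our sign convention makes $\II$ positive for a ball.

\begin{rem}\label{r:corner}
Suppose two boundary faces meet transversally along $E$, at an angle smaller or larger than $\pi$, and both second fundamental forms are positive definite on $TE$. Round the corner along a short curve in the plane of the two defining functions. On the common kernel of their differentials, the new second fundamental form is a nonzero nonnegative combination of the two Hessians. So the rounded part is two-convex.
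\end{rem}

\subsection{Thermodynamic formalism}

\begin{lem}\label{l:thermo}
Suppose a closed nonflat manifold of nonpositive curvature has a totally flat closed geodesic. Then $P(\Sing,q\varphi^u)=P(q\varphi^u)=0$ for $q\ge1$, and $\varphi^u$ has a phase transition at $1$.
\end{lem}

\begin{proof}
For an invariant probability measure $\mu$, the number $-\int\varphi^u\,d\mu$ is the integral of the trace of the shape operator of unstable horospheres \cite[Section 7]{BCFT}. It is nonnegative, and it vanishes for the periodic measure on the given geodesic. By Ruelle's inequality it is at least the entropy $h_\mu$. The variational principle gives the first claim.

For the Liouville measure this number equals the entropy $h$, by Pesin's formula. It is positive, since otherwise all the shape operators vanish and the metric is flat. Hence $P(q\varphi^u)\ge(1-q)h$, and the left derivative at $1$ is negative.
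\end{proof}

\subsection{Riemannian hyperbolization}

\begin{thm}[Ontaneda]\label{t:ont}
Let $B$ be a closed connected manifold of dimension at least $5$ whose fundamental group has trivial Whitehead group. There is a metric $h$ on $B\sqcup B$ with the following property. For arbitrarily large $r_0$ there is a compact negatively curved manifold with boundary $B\sqcup B$ and with a boundary collar isometric to
\[
\big([r_0,r_0+1)\times(B\sqcup B),\ dr^2+e^{2r}h\big).
\]
\end{thm}

This is the part of the proof of \cite[Theorem A]{Ont} that precedes the attachment of an almost flat cusp. Its validity for general cross-sections is recorded in \cite[Section 1]{Bel} and \cite[Theorem 1.1]{FS}, where it is stated with a finite volume end attached to the collar.

\subsection{The symmetric space}\label{s:X}
Let $X$ be the symmetric space of $SO(2,n)$. Its tangent space at the base point is $\p=\R^2\otimes\R^n$, with the isotropy action of $O(2)\times O(n)$. The maximal abelian subspaces are the planes spanned by $e\otimes x$ and $e'\otimes x'$, for orthonormal pairs $(e,e')$ and $(x,x')$.

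A \emph{standard triangle} in $\p$ is a right isosceles triangle with hypotenuse vector $e\otimes x$ and leg vectors $\frac12(e\otimes x\pm e'\otimes x')$. These three vectors are singular. The parallel set of a singular geodesic in $X$ is $\R\times Y$, where $Y$ has constant negative curvature.

Let $\mathbb F\subset X$ be a maximal flat. By the second variation formula, the kernel of $\Hess d(\cdot,\mathbb F)^2$ at $\exp\nu$, for $\nu\perp\mathbb F$, is isomorphic to the space of vectors tangent to $\mathbb F$ that commute with $\nu$. So this nonnegative Hessian has at least $2n-2$ positive eigenvalues everywhere, and at least $2n-1$ off $\mathbb F$. It is invariant under the transvections along $\mathbb F$.

\section{A configuration of vectors}\label{s:vec}

Let $\mathcal R\subset\R^8$ be the $240$ roots of $E_8$. Let $\mathcal E$ be the set of elements $\sigma$ of the Weyl group with $1+\sigma+\sigma^2=0$. We use three classical facts \cite{CS,DGS}.
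\begin{itemize}
\item For uniform $\sigma\in\mathcal E$, the root $\sigma x$ is uniform among the $56$ roots at angle $2\pi/3$ from $x$. The corresponding averaging operator $A$ has eigenvalues $1,-\frac12,\frac17,\frac1{28},-\frac1{14}$, with multiplicities $1,8,35,112,84$. The eigenspace of $-\frac12$ consists of the linear functions.
\item The Weyl group contains the binary icosahedral group, acting freely on $\R^8\setminus\{0\}$. Its elements of order $3$ lie in $\mathcal E$ and do not all commute.
\item A quadratic form that is constant on $\mathcal R$ is a multiple of $|x|^2$.
\end{itemize}

Let $m$ be a large multiple of $4$ and put $n=8m$. We divide the coordinates of $\R^n$ into $m$ \emph{blocks} of size $8$. The words ``polynomial'', ``exponential'' and ``with high probability'' refer to $m\to\infty$. Put $S=\mathcal R^m$. Let $\mathcal Z$ be the set of vectors with $m/4$ blocks in $2\mathcal R$ and all other blocks zero. All vectors of $S\cup\mathcal Z$ have the same length.

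A \emph{triple} is a cyclically ordered triple $t=(x_0,x_1,x_2)$ of such vectors with sum zero. A family of triples is a hypergraph, in which lengths of paths and cycles count triples. \emph{Symmetric} means invariant under $x\mapsto-x$.

For $j\in\Z_3$ let $e_j\in\R^2$ be the unit vector at angle $2\pi j/3$. Define
\[
\mathsf q(u_0,u_1,u_2)=\tfrac32\sum|u_k|^2-\Big|\sum u_k\Big|^2 .
\]
For a function $u(j,x)$ and a triple $t$, put
\[
\Q_t(u)=\sum_{j\in\Z_3}\mathsf q\big(u(j,x_0),u(j+1,x_1),u(j+2,x_2)\big).
\]

\begin{prop}\label{p:vec}
For large $m$ there are a symmetric set $Z\subset\mathcal Z$ and disjoint symmetric families of triples, $\T_S$ in $S$ and $\T_Z$ in $S\cup Z$, with positive symmetric weights, such that the following hold. Here $\Q_S$ and $\Q_Z$ are the weighted sums of $\Q_t$ over the two families.
\begin{enumerate}
\item The hypergraph $\T_S\cup\T_Z$ has polynomial degrees and no cycles of length at most $4$. Distinct points of $Z$ are at distance at least $3$.
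\item Let $u:\Z_3\times(S\cup Z)\to\R$ have sum zero on $\Z_3\times S$. Then $\Q_S(u)\ge0$. If $\Q_S(u)=0$, then $\Q_Z(u)\ge0$. If both vanish, then $u(j,x)$ is a linear function of $e_j\otimes x$.
\item The bivectors $x_0\wedge x_1$ of the triples of $\T_S$ span $\Lambda^2\R^n$.
\item There are pairs $(z_i,z_i')$ in $Z$, with all the vectors $\pm z_i,\pm z_i'$ distinct, such that a quadratic form taking equal values on each pair is a multiple of $|x|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: the family $\T_S$.} Put $L=m^{12}$ and choose $\sigma_1,\dots,\sigma_L\in\mathcal E^m$ independently and uniformly. Consider the mean zero functions on $\mathcal E^m$ that are sums of functions of two blocks. They have a uniformly bounded orthonormal basis $(\psi_k)$ of size $O(m^2)$. By Hoeffding's inequality, with high probability the empirical means of all $\psi_k$ and $\psi_k\psi_l$ are within $m^{-4}$ of their expectations.

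We can therefore solve $\sum_iw_i\psi_l(\sigma_i)=0$ for all $l$ with $w_i=1+\sum_kc_k\psi_k(\sigma_i)$ and $c_k=O(m^{-4})$. After normalization, $w_i=(1+O(m^{-2}))/L$ is a probability vector under which any two blocks are exactly independent and uniform. Let $\T_S$ consist of the triples $(x,\sigma_ix,\sigma_i^2x)$, $x\in S$, with weight $w_i$.

To prove (3), let $\omega$ be a 2-form with $\omega(x,\sigma_ix)=0$ for all $i$ and all $x\in S$. The function $\sigma\mapsto\omega(x,\sigma x)^2$ is a sum of functions of two blocks. Its uniform mean is thus zero, so it vanishes on $\mathcal E^m$. Inverting one block of $\sigma$ shows that $\omega(x,y)=0$ whenever $y\perp x$ is supported in one block. Changing signs of blocks of $x$ now gives $\omega=0$.

\textbf{Step 2: the form $\Q_S$.} Put $Bu=\sum w_i\,u\circ\sigma_i$. The space $L^2(S)$ has dimension $240^m$, so the matrix Hoeffding inequality \cite[Theorem 1.3]{Tr} gives $\|B-A^{\otimes m}\|<1/10$ with high probability. The form $\Q_S(u)$ is a positive multiple of
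\[
\tfrac14\|u\|^2-\langle u,(P\otimes B)u\rangle ,
\]
where $P$ is the cyclic shift of $\Z_3$.

The sums of functions of two blocks form a subspace of $L^2(S)$. Both it and its orthogonal complement are invariant under every $\sigma_i$. On the complement, $\|B\|<\frac18+\frac1{10}<\frac14$. On the subspace, $B=A^{\otimes m}$ exactly, and the symmetric part of $P$ has eigenvalues $1,-\frac12,-\frac12$.

Hence $\Q_S\ge0$ on functions of mean zero, with kernel $V_1\oplus V_2$. Here $V_1$ consists of the linear functions of $e_j\otimes x$. The space $V_2$ consists of the quadratic forms in $x$, independent of $j$, whose diagonal blocks vanish.

\textbf{Step 3: the set $Z$.} For $z\in\mathcal Z$, let $y$ range over the vectors that vanish on the nonzero blocks of $z$ and have all other blocks in $\mathcal R$. Then $-z/2\pm y\in S$. For $u\in V_2$ write
\[
u(-z/2\pm y)=u(z/2)\pm u'(z,y)+u(y),\qquad
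\mathcal B_z(u)=\mathbb E_y\big[3u'(z,y)^2-u(y)^2\big]-9u(z/2)^2 .
\]
For uniform $z$, a given pair of blocks contains two, one or no nonzero blocks of $z$ with respective probabilities
\[
p_2=\frac{m-4}{16(m-1)},\qquad p_1=\frac{6m}{16(m-1)},\qquad p_0=\frac{9m-12}{16(m-1)} .
\]
The components of $u$ for different pairs of blocks are orthogonal. So, with the normalized norm of $L^2(S)$,
\begin{equation}\label{e:B}
\mathbb E_z\mathcal B_z(u)=(3p_1-p_0-9p_2)\|u\|^2=\frac3{m-1}\|u\|^2 .
\end{equation}
By Carath\'eodory's theorem, the same identity holds for a symmetric probability measure $\nu$ with support of polynomial size.

A quadratic form that is not a multiple of $|x|^2$ takes different values on exponentially many disjoint pairs in $\mathcal Z/{\pm1}$. Indeed, suppose it has a nonzero off-diagonal block. Fix two roots on which that block is nonzero, complete their doubles arbitrarily to a point of $\mathcal Z$, and vary the two signs. If instead it is block diagonal, it takes different values on two roots, in the same block or in different blocks, and we complete both doubles in the same way.

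So the pairs in (4) can be chosen greedily, at most $n^2$ in all. Let $Z$ consist of these points, their negatives, and the support of $\nu$.

\textbf{Step 4: the family $\T_Z$.} For each pair $\pm z$ in $Z$, take $L$ independent uniform samples $(y,\sigma)$, with $y$ as above and $\sigma\in\mathcal E^m$. Let $Y_z$ be the list of the $3L$ vectors $y,\sigma y,\sigma^2y$, and put $Y_{-z}=-Y_z$. Each list has sum zero. Let $\T_Z$ consist of the triples
\[
(z,\,-z/2+y,\,-z/2-y),\qquad y\in Y_z,
\]
with weight $\nu(z)/3L$.

Put $a=u(j+1,-z/2+y)$ and $a'=u(j+2,-z/2-y)$, and let $\av$ denote the average over $Y_z$. The contribution of $(j,z)$ to $\Q_Z$ is minimized by $u(j,z)=2\av(a+a')$, uniquely if $\nu(z)>0$. The minimum is $\nu(z)$ times
\begin{equation}\label{e:red}
\av\big(\tfrac12a^2+\tfrac12a'^2-2aa'\big)-2\big(\av(a+a')\big)^2 .
\end{equation}
Let $\overline\Q$ be the resulting form on functions on $\Z_3\times S$. It is invariant under $x\mapsto-x$. So it has no cross term between the odd space $V_1$ and the even space $V_2$.

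Let $u(j,x)=\langle e_j,\Theta x\rangle$ be in $V_1$, and put $\xi=-\Theta z/2$ and $\eta=\Theta y$. Since $\av\eta=0$, the mean of \eqref{e:red} over $j$ is
\[
\big(\tfrac12+\tfrac12-1\big)|\xi|^2+\big(\tfrac12-\tfrac12\big)\av|\eta|^2=0 .
\]
The minimizing value is $u(j,z)=\langle e_j,\Theta z\rangle$.

For $u\in V_2$, replacing $\av$ by $\mathbb E_y$ turns \eqref{e:red} into $\mathcal B_z(u)$. The space $V_2$ has a uniformly bounded orthonormal basis of $O(m^2)$ monomials. With high probability the replacement changes every matrix entry by $O(m^{-4})$. By \eqref{e:B}, $\overline\Q$ is then positive definite on $V_2$. It remains so after a small symmetric perturbation that makes $\nu$ positive on all of $Z$. This proves (2).

\textbf{Step 5: short cycles.} A cycle of length $\ell\le4$ in $\T_S$ gives a fixed point in $S$ of a word $\sigma_{i_1}^{\pm1}\cdots\sigma_{i_\ell}^{\pm1}$ whose cyclically adjacent indices differ.

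The letters of any such word can be given values of order $3$ in the binary icosahedral group so that the word is nontrivial. If some letter occurs once, inverting its value changes the value of the word. Otherwise the word is $a^{\pm1}b^{\pm1}a^{\pm1}b^{\pm1}$. We then take noncommuting values if it is a commutator, and a suitable $b=a^{\pm1}$ if it is not.

Each block has such values with probability at least $|\mathcal E|^{-4}$, and one such block excludes fixed points. There are only polynomially many words. So with high probability $\T_S$ has no cycle of length at most $4$.

Call the listed points $-z/2\pm y$ \emph{ends}. We claim that with high probability no reduced word of length at most $3$ in the $\sigma_i^{\pm1}$, including the empty word, takes one end to another. Fix the word and the two ends.
\begin{itemize}
\item Suppose the ends come from different samples, or from different members of one triple $y,\sigma y,\sigma^2y$. Given the first end and the $\sigma_i$, the second is uniform on exponentially many points.
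\item Otherwise the ends are distinct points that differ by signs of blocks, so the word is nonempty. It then has a letter that occurs once, and the image of the first end is conditionally uniform on $56^m$ points.
\end{itemize}
A union bound proves the claim. So $\T_Z$ is a disjoint union of stars, and a path in $\T_S$ between two ends has length at least $4$. This proves (1).
\end{proof}

\section{A rigid complex}\label{s:rig}

Fix the data of Proposition \ref{p:vec} and a root $\lambda$ in the first block. Define
\[
\chi(0,x)=1,\qquad \chi(1,x)=\chi(2,x)=(-1)^{\langle x,\lambda\rangle}.
\]
This is the value at $e_j\otimes x$ of a character of the lattice $(\Z e_0+\Z e_1)\otimes E_8^m$. It equals $1$ for $x\in Z$. From now on we rescale the vectors of $S\cup Z$ to unit length.

\subsection{Construction}
Start with two vertices $b,w$ and an edge from $b$ to $w$ for each $(j,x)\in\Z_3\times(S\cup Z)$. The \emph{vector} of this edge is $e_j\otimes x\in\p$.

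For each triple $t=(x_0,x_1,x_2)$ of $\T_S\cup\T_Z$, attach the cone over the complete bipartite graph with vertices $b_p,w_q$, where $p,q\in\Z_3$. The edge $b_{j-k}w_{j+k}$ is attached to $(j,x_k)$. Put $e_j^\perp=(e_{j+1}-e_{j+2})/\sqrt3$ and $x_k^\perp=(x_{k+1}-x_{k+2})/\sqrt3$. The vectors
\begin{equation}\label{e:iota}
\iota_{j-k}=\tfrac12(e_j\otimes x_k+e_j^\perp\otimes x_k^\perp),\qquad
\iota'_{j+k}=\tfrac12(e_j\otimes x_k-e_j^\perp\otimes x_k^\perp)
\end{equation}
depend only on the indicated indices, and $\sum\iota_p=\sum\iota'_q=0$. Give the vector $\iota_p$ to the edge from $b_p$ to the apex, and $\iota'_q$ to the edge from the apex to $w_q$. All triangles are now standard. Call this complex $K_1$.

Next we introduce a twist. The cocycle $\chi$ defines a double cover of $K_1$ with vertices $b_\pm,w_\pm$. The lift of $(j,x)$ starting at $b_\epsilon$ ends at $w_{\epsilon\chi(j,x)}$. The map $x\mapsto-x$, composed with the deck transformation, is a free involution of this cover.

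Let $K_2$ be the quotient, with vertices $b,w$ represented by $b_+,w_+$. Its links, and the vectors in them, are those of $K_1$. The difference is that the edge $(j,x)$, which leaves $b$ with vector $\theta=e_j\otimes x$, arrives at $w$ with vector $\chi(j,x)\theta$.

For $z\in Z$, the edges $(j,z)$ and $(j,-z)$ form a loop $\gamma_{j,z}$. For each $j$ and each pair $(z,z')$ in Proposition \ref{p:vec}(4), join $\gamma_{j,z}$ to $\gamma_{j,z'}$ by a cylinder made of two unit squares. Cut each square along its diagonals. Call the result $K$, and put $\Gamma=\pi_1K$.

The rule $j\mapsto-j$ defines an involution $R$ of $K$ that exchanges $b$ and $w$. On vectors it acts by $\overline R(e_j\otimes x)=-e_{-j}\otimes x$.

\begin{lem}\label{l:K}
The complex $\widetilde K$ is CAT(0), the links of $b$ and $w$ have girth greater than $2\pi$, and $\Gamma$ is hyperbolic. There is a map $D_0:\widetilde K\to\p$ that takes triangles isometrically to standard triangles and is injective on closed vertex stars. It is equivariant for an affine action of $\Gamma$ and the lifts of $R$, with linear parts in $O(2)\times O(n)$.
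\end{lem}

\begin{proof}
The link of $b$ in $K_2$ covers the incidence graph of the hypergraph, and its edges have length $\pi/4$. The cylinders add disjoint arcs of length $\pi$ between points of $\Z_3\times Z$. By Proposition \ref{p:vec}(1), the girth is at least $5\pi/2$. The same holds at $w$. All other links have girth $2\pi$, so $\widetilde K$ is CAT(0). Every triangle has a vertex at $b$ or $w$, so there is no flat plane.

For each pair $(z,z')$ choose generic unit vectors $y\perp z$ and $y'\perp z'$, and $k\in O(n)$ with $kz'=z$ and $ky'=-y$. Let the cylinder leave its two boundary loops in the directions $e_j^\perp\otimes y$ and $e_j^\perp\otimes y'$, with transition map $1\otimes k$. These choices are compatible with $\overline R$. Integrating the edge vectors gives $D_0$.

A sector of a cone at $b$ is
\[
\{s\,e_j\otimes x_k+s'e_j^\perp\otimes x_k^\perp:\ s\ge s'\ge0\}.
\]
By the singular value decomposition, a point with $s>s'$ determines $(j,x_k)$, and it determines the triple if also $s'>0$. A point with $s=s'>0$, viewed as a map $\R^2\to\R^n$, determines the triple and $j-k$. So distinct sectors meet only as they do in $K$. The half-planes of the cylinders create no new intersections, by genericity. The vertex $w$ is symmetric to $b$. At an apex, the $\iota_p$ and the $\iota'_q$ span orthogonal planes, and the centers of squares are clear.
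\end{proof}

For $j\in\{1,2\}$ and $\epsilon=\pm1$, choose a basis $B_{j,\epsilon}$ of $\R^n$ in $\{x\in S:\chi(j,x)=\epsilon\}$. Choose one more vector $x_*\in S$. We require all these vectors and their negatives to be at mutual distance at least $3$ in the hypergraph.

This can be done greedily. Degrees are polynomial, and each of the two sets has exponentially many points off any hyperplane. Also, $x$ and $-x$ are never within distance $2$, because adjacent vectors have inner product $-\frac12$.

Let $\G^-$ be the graph formed by the edge $e_*=(0,x_*)$ and the edges $(j,\pm x)$ with $x\in B_{j,\epsilon}$. Put $\G^+=R\G^-$ and $\G^0=\G^-\cup\G^+$. These graphs have the following properties.
\begin{enumerate}
\item[(G1)] $\G^-\cap\G^+=e_*$, and distinct edges of $\G^0$ are at distance at least $3\pi/2$ in the links.
\item[(G2)] For each value of $\chi$, the vectors $\theta(e)$ of the edges of $\G^-$ with that value span $\p$. They satisfy a relation $\sum\mu_e\theta(e)=0$ with all $\mu_e>0$.
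\end{enumerate}
The relation exists because each of the two families contains a symmetric spanning set.

Finally, let $K'$ be obtained from $K$ by attaching $\G^-\times[0,1]$, with $(p,0)\sim p$ and $(p,1)\sim Rp$. The segments $\{b\}\times[0,1]$ and $\{w\}\times[0,1]$ form the \emph{vertical loop}.

\subsection{Key inequality}

\begin{lem}\label{l:cone}
Let $b_p,w_q$, for $p,q\in\Z_3$, be points of a Hadamard manifold. Put $u_{pq}=\log_{b_p}w_q$ and $u'_{qp}=\log_{w_q}b_p$. Then
\[
\sum_p\mathsf q(u_{p0},u_{p1},u_{p2})+\sum_q\mathsf q(u'_{q0},u'_{q1},u'_{q2})\le0 .
\]
\end{lem}

\begin{proof}
Let $c$ be the barycenter of the six points. Put $y_p=\log_{b_p}c$, $y'_q=\log_{w_q}c$, $\beta_p=\log_cb_p$ and $\beta_q'=\log_cw_q$. Adding \eqref{e:cos}, squared, at the three corners of the triangle $b_pw_qc$ gives
\[
|u_{pq}|^2+|y_p|^2+|y'_q|^2\le2\langle u_{pq},y_p\rangle+2\langle u'_{qp},y'_q\rangle+2\langle\beta_p,\beta'_q\rangle .
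\]
Sum over $p$ and $q$. The last terms contribute $-2|\sum\beta_p|^2\le0$. Since $2\langle s,y\rangle-3|y|^2\le|s|^2/3$, we obtain
\begin{equation}\label{e:cone}
3\sum_{p,q}|u_{pq}|^2\le\sum_p\Big|\sum_qu_{pq}\Big|^2+\sum_q\Big|\sum_pu'_{qp}\Big|^2 ,
\end{equation}
which is the claim.
\end{proof}

\subsection{Rigidity}

\begin{thm}\label{t:rig}
Let $M'$ be a closed nonpositively curved manifold of dimension $2n+1$. Suppose a map $\Phi:K'\to M'$ is injective on $\pi_1K$ and takes the vertical loop to an essential loop. Then $M'$ contains a totally flat closed geodesic whose lifts bound flat strips.
\end{thm}

\begin{proof}
\textbf{Step 1: linearity at the vertices.} Homotope $\Phi$ so that it minimizes the total energy of the edges $(j,x)$, $x\in S$. A minimizer exists because $M'$ is compact. Make the edges with $x\in Z$ geodesic too, and parametrize all edges by $[0,1]$.

Let $u_b(j,x)$ be the initial velocity of the edge leaving $b$ with vector $e_j\otimes x$. Let $u_w(j,x)$ be the terminal velocity of the edge arriving at $w$ with that vector, and put $\bar u_w(j,x)=u_w(-j,x)$. By the first variation formula, these functions have sum zero on $\Z_3\times S$.

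Each cone lifts to $\widetilde{M'}$. Summing Lemma \ref{l:cone} with weights gives
\[
\Q_S(u_b)+\Q_S(\bar u_w)\le0,\qquad \Q_Z(u_b)+\Q_Z(\bar u_w)\le0 .
\]
Apply Proposition \ref{p:vec}(2) to each coordinate. All four terms vanish, and equality holds in \eqref{e:cone} for every cone. Moreover there are linear maps $\Lambda_v:\p\to T_{\Phi(v)}M'$ with
\[
u_v(j,x)=\Lambda_v(e_j\otimes x),\qquad v\in\{b,w\}.
\]
Put $G_v(\theta)=|\Lambda_v\theta|^2$.

\textbf{Step 2: the vertical direction.} By (G2) and linearity, $\Phi$ and $\Phi\circ R$ are critical points of the energy on $\G^-$ with weights $\mu_e$. They are homotopic through $\G^-\times[0,1]$. Straighten this homotopy so that $b$ and $w$ move along geodesics $c_b(t)$ and $c_w(t)$, and all edges are geodesic at every time. Let $\partial_s$ and $\partial_t$ be the edge and time derivatives. The second derivative of the energy is a positive multiple of
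\[
\sum_e\mu_e\int_0^1\Big(|\nabla_s\partial_t|^2-\langle\mathcal K(\partial_t)\partial_s,\partial_s\rangle\Big)\,ds\ \ge0 .
\]
The first derivative vanishes at $t=0$ and at $t=1$. Therefore
\begin{equation}\label{e:par}
\nabla_s\partial_t=\nabla_t\partial_s=0,\qquad\mathcal K(\partial_t)\partial_s=0 .
\end{equation}
So parallel transport along $c_b$ takes $\Lambda_b\theta$ to $\Lambda_w\overline R\theta$ for every $\theta\in\p$. In particular,
\begin{equation}\label{e:GR}
G_b=G_w\circ\overline R .
\end{equation}
Since $\langle\partial_t,\partial_s\rangle$ is constant along each edge $e$, we have
\[
\langle\dot c_b(0),\Lambda_b\theta(e)\rangle=\chi(e)\,\langle\dot c_w(0),\Lambda_w\theta(e)\rangle .
\]
The edges with $\chi=1$ span $\p$, and so do those with $\chi=-1$. Thus the two linear functionals of $\theta$ appearing here are both equal and opposite. Hence $\partial_t\perp\partial_s$ at $t=0$, and by \eqref{e:par} for all $t$.

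\textbf{Step 3: the maps $\Lambda_v$ are injective.} By linearity, $\Phi(\gamma_{j,z})$ is a closed geodesic of length $2\sqrt{G_v(e_j\otimes z)}$, for either choice of $v$. Freely homotopic closed geodesics have equal length. The cylinders and Proposition \ref{p:vec}(4) therefore show that $G_v(e_j\otimes x)$ is a multiple of $|x|^2$, with the same coefficient for both $v$.

The three tensors $e_j\otimes e_j$ span $\mathrm{Sym}^2\R^2$. So the bilinear form of $G_v$ is
\[
(e\otimes x,\ e'\otimes x')\longmapsto a(e,e')\langle x,x'\rangle+\det(e,e')\,\omega_v(x,x'),
\]
where $a$ is symmetric and nonnegative, and $\omega_v$ is alternating.

Equality in \eqref{e:cone} reads
\[
3\sum_{p,q}G_b(\iota_p+\iota'_q)=9\sum_pG_b(\iota_p)+9\sum_qG_w(\iota'_q).
\]
That is, $\sum G_b(\iota'_q)=\sum G_w(\iota'_q)$. By \eqref{e:iota} this says $\omega_b(x_0,x_1)=\omega_w(x_0,x_1)$. Proposition \ref{p:vec}(3) gives $\omega_b=\omega_w$. On the other hand, \eqref{e:GR} gives $\omega_b=-\omega_w$ and $a(e_0,e_0^\perp)=0$. So $\omega_v=0$, and $a$ is diagonal in the basis $e_0,e_0^\perp$.

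If $a(e_0,e_0)=0$, all edges $(0,x)$ have constant image. If $a(e_0^\perp,e_0^\perp)=0$, the edges $(1,x)$ and $(2,x)$ have the same image. Both are impossible, because two distinct edges form an essential loop in the locally CAT(0) complex $K$. Hence $\Lambda_b$ and $\Lambda_w$ are injective.

\textbf{Step 4: conclusion.} The images of $\Lambda_b$ and $\Lambda_w$ are hyperplanes. The geodesic $c_b$ runs from $\Phi(b)$ to $\Phi(w)$, and $c_w$ runs back. They have the same speed by \eqref{e:par}. Both are orthogonal to these hyperplanes at their endpoints.

Their concatenation $c$ is essential. So the speed is positive and neither segment retraces the other. Thus $c$ is a smooth closed geodesic. By \eqref{e:par}, $\mathcal K(\dot c)$ vanishes on the hyperplane $\dot c^\perp$, so $c$ is totally flat.

The involution $R$ reverses $e_*$, so $e_*\times[0,1]$ closes up to a M\"obius band bounded by $c$. By \eqref{e:par}, a lift of this band joins two lifts of $c$ by orthogonal segments of constant positive length. These two geodesics are distinct and parallel, so they bound a flat strip.
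\end{proof}

\section{Extension across a two-convex boundary}\label{s:ext}

Consider a metric $dt^2+k_t$, with $\II=\frac12k_t'$ and shape operator $A$. Every 2-plane is spanned by vectors $V$ and $bW+c\,\partial_t$, with $V,W$ tangent to a slice. The curvature tensor on this pair is
\[
b^2\mathsf T+2bc\,\mathsf M+c^2\mathsf N .
\]
By the Gauss, Codazzi and Riccati equations,
\begin{equation}\label{e:curv}
\begin{gathered}
\mathsf T=\mathrm{Rm}^{k_t}(V,W,W,V)-\det\II|_{V,W},\qquad
\mathsf M=\pm(d^\nabla\II)(V,W,V),\\
\mathsf N=-\tfrac12k_t''(V,V)+|AV|^2 .
\end{gathered}
\end{equation}
For symmetric forms we write
\[
(a\wedge a')(V,W)=a(V,V)a'(W,W)+a(W,W)a'(V,V)-2a(V,W)a'(V,W).
\]

\begin{lem}\label{l:kick}
Let $N$ be a compact domain with two-convex boundary in a nonpositively curved manifold $(\Omega,g)$. Let $\mu>0$ be a continuous function on $\partial N$ with $\II>-\mu g$. For small $\ep$ there is a metric $g_\ep$ near the closed $\ep$-neighborhood $N_\ep$ of $N$ that equals $g$ on $N$, is negatively curved off $N$, and makes $\partial N_\ep$ strictly convex.

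For any fixed smooth function $F$, on the added collar,
\[
\Hess_{g_\ep}F=\Hess_gF+O(\mu|dF|)+o(1)\qquad(\ep\to0),
\]
with an absolute implied constant. If $N$ is a regular sublevel set of $F$, then $\Hess_{g_\ep}F\ge\Hess_gF-o(1)$. The metric can be chosen invariant under a finite group of isometries preserving $N$ and $\mu$.
\end{lem}

\begin{proof}
There is a Riemannian metric $a$ on $\partial N$ with
\[
a<\mu g,\qquad \II+a>0,\qquad a\wedge\II>0\ \text{ on all 2-planes}.
\]
Indeed, at a point with principal curvatures $\lambda_1\le\lambda_2\le\cdots$, choose $\mu'$ with $\max(0,-\lambda_1)<\mu'<\mu$. Take
\[
a=\mathrm{diag}\big(\mu',\min(\lambda_2,\mu'),\min(\lambda_3,\mu'),\dots\big).
\]
Relative to $a$, one eigenvalue of $\II$ exceeds $-1$ and the others are at least $1$, so the three conditions hold. They are open and convex in $a$. Hence we may patch by a partition of unity and average over the group.

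Let $\phi$ vanish for $t\le0$, with $\phi'(t)=e^{1-\ep/t}$ for $t>0$. On $(0,\ep]$ we have
\[
0<\phi'\le1,\qquad\phi\le\ep\phi',\qquad\phi''\ge\phi'/\ep .
\]
In Fermi coordinates put $g_\ep=g+2\phi(t)a$. For $a$-orthonormal $V,W$, the quantities in \eqref{e:curv} change by
\[
\Delta\mathsf T=-\phi'\,a\wedge\II_t-\phi'^2+O(\phi)\le-\kappa\phi',\qquad
\Delta\mathsf M=O(\phi'),\qquad
\Delta\mathsf N=-\phi''+O(\phi')\le-\frac{\phi'}{2\ep},
\]
where $\kappa>0$ is independent of $\ep$. For small $\ep$ the change is negative definite in $(b,c)$. So the curvature is negative for $0<t\le\ep$, and slightly beyond. At $t=\ep$ the second fundamental form is $\II_\ep+a>0$.

Comparing Christoffel symbols, we find
\[
\Hess_{g_\ep}F-\Hess_gF=\phi'\big((\partial_tF)\,a-2a(\nabla F,\cdot)\,dt\big)+O(\ep).
\]
This gives both statements about $F$.
\end{proof}

\begin{prop}\label{p:close}
Let $N$ be as in Lemma \ref{l:kick}, with $\dim N\ge6$. Suppose $\partial N$ is connected and $\pi_1\partial N$ has trivial Whitehead group. Then two disjoint copies of $N$ embed isometrically in a closed manifold of the same dimension that is negatively curved outside them.
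\end{prop}

\begin{proof}
Apply Lemma \ref{l:kick} to $N\sqcup N$. Just outside the new boundary the metric is $dt^2+k_t$ for $0\le t\le\delta$, with negative curvature and $A>0$. Extend $k_t$ to all $t\ge0$ so that it eventually equals the metric $h$ of Theorem \ref{t:ont}.

Choose a smooth convex function $\psi$ that vanishes for $t\le0$ and has $\psi'=\lambda$ for $t\ge\delta$. Consider the metric $dt^2+e^{2\psi}k_t$. Let $V,W$ be $k_t$-orthonormal. On the rescaled orthonormal vectors, the three quantities in \eqref{e:curv} become
\[
e^{-2\psi}(\mathsf T+\det A|_{V,W})-\det(A+\psi')|_{V,W},\qquad e^{-\psi}\mathsf M,\qquad
\mathsf N-\psi''-\psi'^2-2\psi'\langle AV,V\rangle .
\]
For $t\le\delta$, the resulting form in $(b,c)$ is at most the old form at $(e^{-\psi}b,c)$, so it is negative. For $t\ge\delta$ the curvature is $-\lambda^2+O(\lambda)$, which is negative for large $\lambda$.

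After we multiply lengths by $\lambda$, the ends are eventually $dr^2+e^{2r}h$. Truncate them, glue in the manifold of Theorem \ref{t:ont}, and scale back.
\end{proof}

\section{Thickening the complex}\label{s:thick}

\begin{prop}\label{p:thick}
There is a compact connected domain $N_1$ with strictly convex boundary in a nonpositively curved $2n$-manifold with the following properties. It contains $K$ in its interior, the inclusion is an isomorphism on $\pi_1$, and $R$ extends to an isometric involution. There are smooth functions $U$, $\tau^0$, $\tau^-$ and $\tau^+=\tau^-\circ R$ on $N_1$ such that:
\begin{enumerate}
\item $\Hess U$ has at least $2n-2$ positive eigenvalues everywhere.
\item Each $\tau\in\{\tau^0,\tau^\pm\}$ is convex on $\{\tau\le6\}$, strictly convex on $\{2\le\tau\le6\}$, and greater than $6$ on $\partial N_1$.
\item The set $C^\pm=\{\tau^\pm\le2\}$ is a regular sublevel set. It contains $\G^\pm$ in its interior and lies in $\{\tau^0<4\}$. The set $C^+\cap C^-$ contains no complete geodesic.
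\item $\Hess\tau^\pm$ has at least $2n-1$ positive eigenvalues on $\{\tau^\pm\ge2,\ \tau^0\le6\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Multiply the metric of $K$, and the map $D_0$, by a large number $T$. The constants $c,C>0$ below are independent of $T$. Every construction is made equivariantly on the universal cover.

\textbf{Step 1: a locally symmetric neighborhood.} To an oriented edge $vv'$ of $\widetilde K$ assign the transvection $\exp(D_0v'-D_0v)$. The three transvections around a triangle commute and have product $1$. So the product $g_v$ along an edge path from a base vertex to $v$ is well defined. On the star of $v$ put
\[
D(p)=g_v\exp(D_0p-D_0v)\in X .
\]
These formulas agree on common triangles. The map $D$ takes each triangle isometrically into a maximal flat, with singular sides. It is equivariant for $\Gamma$ and the lifts of $R$.

On stars, $D_0$ is injective and piecewise linear, hence bi-Lipschitz. By \eqref{e:cos} there are constants $c_0,C_0$ such that
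\begin{equation}\label{e:bilip}
d(p,p')\le C_0\,d(Dp,Dp')\qquad\text{whenever }d(p,p')\le c_0T .
\end{equation}
Fix $c_1$ small compared with $c_0/C_0$. Take the disjoint union of the open balls $B(Dp,c_1T)$, $p\in\widetilde K$. Glue two of them along their intersection in $X$ whenever $d(p,p')<2C_0c_1T$.

By \eqref{e:bilip} this is an equivalence relation. Two inequivalent points either have different images in $X$ or lie in disjoint balls, so the quotient is a Hausdorff manifold. The group $\Gamma$ acts freely and properly on it. The quotient $\Omega$ is locally isometric to $X$, contains $K$, and carries the involution $R$. The map $\Gamma\to\pi_1\Omega$ is injective.

Distances to particular vertices, edges and flats will be measured in $X$, through the developing map. Let $d_i$ be the distance in $\Omega$ to the $i$-skeleton of $K$. Fix a small $\rho<c_1$, and put
\[
r=\rho T/100,\qquad W=\{d_2<T^{1/4},\ d_0>r/2\}.
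\]

\textbf{Step 2: an almost convex function on $W$.} The triangles containing an edge $e$ develop into half-planes $\R\times\ell_i$ in its parallel set $\R\times Y$. Here the $\ell_i$ are distinct rays from one point $o$. Let $C_e$ be the product of $\R$ with the convex hull of these rays. Since $Y$ has constant negative curvature, a point of this hull at distance $y$ from $o$ is within $Ce^{-cy}$ of some $\ell_i$.

By \eqref{e:bilip}, a point of $W$ with $d_1<3\sqrt T$ is near a single edge $e$. The other edges, and the triangles not containing $e$, are at distance at least $cT$. A point of $W$ with $d_1>\sqrt T/2$ is near a single triangle, with flat $\mathbb F$, and the other triangles are at distance at least $c\sqrt T$. Where both descriptions apply,
\[
0\le d(\cdot,\mathbb F)^2-d(\cdot,C_e)^2\le Ce^{-c\sqrt T}<T^{-3}.
\]

Let $\zeta$ be a smooth cutoff equal to $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. The function
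\[
\max\big\{d(\cdot,C_e)^2,\ d(\cdot,\mathbb F)^2-T^{-3}\zeta(d_1-\sqrt T)\big\}
\]
equals $d(\cdot,C_e)^2$ for $d_1\le\sqrt T$ and $d(\cdot,\mathbb F)^2$ for $d_1\ge\sqrt T+1$. These formulas extend it to a neighborhood of $\overline W$. The Hessian of $d_1$ is bounded in the transition zone, so the second derivative of this function along geodesics is at least $-CT^{-3}$.

Convolution gives a smooth function $h$ on $W$ with
\[
\Hess h\ge-CT^{-3},\qquad (d_2-C)_+^2-\tfrac1{100}\le h\le d_2^2+\tfrac1{100}.
\]
It is as $C^2$-close as we wish to $d(\cdot,\mathbb F)^2$ on $\{d_1\ge2\sqrt T\}$.

\textbf{Step 3: a two-convex domain.} For an acute vertex $v$ put $\psi_v=T^{-2}d(\cdot,v)^2$. For a right-angled vertex add $1/8$ to this formula. Near a triangle, let $\Psi$ be the $\smin$ of the three functions of its vertices. Near a side, the function of the opposite vertex exceeds the minimum by at least $1/8-o(1)$, and so is ignored. Hence $\Psi$ is well defined on $W$.

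We have $-\frac1{100}\le\Psi\le\frac12$ and $\Hess\Psi\ge-CT^{-2}$. Moreover $\Hess\Psi\ge2T^{-2}$ where $d_0\le2r$, and the same bound holds on a hyperplane where $d_1\le2\sqrt T$. Put
\[
U=\smin\big(h+\Psi,\ d_0^2-r^2\big)
\]
on the open set where at least one argument is less than $4$, omitting the first argument outside $W$. This function is smooth, since the first argument is ignored near $\partial W$.

Choose a regular value $s\in(2,3)$ and put $N=\{U\le s\}$. This is a compact $R$-invariant neighborhood of $K$. There are three cases at a point of $N$.
\begin{itemize}
\item If $d_0\le2r$, both arguments are strictly convex. So $\Hess U$ is positive on a hyperplane.
\item If $d_0\ge2r$ and $d_1\le2\sqrt T$, then $\Hess U\ge2T^{-2}-CT^{-3}>0$ on a hyperplane.
\item Otherwise $\Hess U\ge\Hess d(\cdot,\mathbb F)^2-CT^{-2}$ and $d(\cdot,\mathbb F)\le2$. On $\partial N$ we also have $d(\cdot,\mathbb F)\ge1$. Section \ref{s:X} applies, with bounds independent of $T$.
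\end{itemize}
Thus $\Hess U$ has at least $2n-2$ positive eigenvalues on $N$, and at least $2n-1$ on $\partial N$. In particular, $\partial N$ is two-convex.

Where $d_0\ge2r$, a segment of bounded length from $\partial N$ to $K$ lowers $U$ by more than $1$. Since $\Hess U\ge-CT^{-2}$ along it, we get $|dU|\ge c$ on this part of $\partial N$. Therefore
\begin{equation}\label{e:almost}
\II>-CT^{-2}g\qquad\text{on }\partial N\cap\{d_0\ge2r\}.
\end{equation}

\textbf{Step 4: the fundamental group.} Subdivide finely a loop in the interior of $N$. Replace each subdivision point by a nearest point of $K$, and join consecutive points by geodesics of $K$. Connect the two loops by geodesic tracks in $\Omega$.

Near a vertex, $K$ is a geodesic cone, so passing to a nearest point does not increase $d_0$. Along a track starting in $\{d_0<2r\}$, the convex function $d_0$ therefore stays below its initial value, up to an error that tends to zero with the mesh. A track starting where $h+\Psi<4$ has bounded length, and $h+\Psi<1$ on $K\cap W$. Either this track lies in $\{d_0<r\}\subset N$, or it lies in $W$. In the second case, almost convexity keeps $h+\Psi$ below the larger of $2$ and its initial value.

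Since $\smin$ is monotone, all tracks stay in $N$. Hence $N$ is connected and $\pi_1N=\Gamma$.

\textbf{Step 5: convex neighborhoods of the graphs.} Let $\G$ be $\G^-$ or $\G^0$. For a point of $N$, let $\mathsf d_\G$ be the distance in $K$ from a nearest point of $K$ to $\G$, divided by $\rho T$. The region
\[
\mathcal D=\{\mathsf d_\G\ge\tfrac14,\ \mathsf d_{\G^0}\le9\}
\]
lies in $\{d_0>3r\}$, and so within bounded distance of $K$.

Near a vertex $v\in\{b,w\}$, let $\alpha$ be the distance in the link to the nearest edge $e$ of $\G$. On $\mathcal D$, both $\mathsf d_\G$ and $\alpha$ are well defined up to $O(1/T)$. For a sector $\pi/2\le\alpha\le3\pi/4$, let $\beta$ be the Busemann function of the ray opposite to its bisector, in its flat. On the sector, $\beta=d(\cdot,v)\cos(\alpha-5\pi/8)$.

Using (G1), define a function on $\mathcal D$ by
\[
\begin{cases}
d(\cdot,e)&\text{along an edge $e$ of $\G$, and for }\alpha\le\pi/2,\\
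\max\{d(\cdot,e),\,1.05\,\beta\}&\text{for }\pi/2\le\alpha\le5\pi/8,\\
\max\{1.05\,\beta,\,d(\cdot,v)\}&\text{for }5\pi/8\le\alpha\le3\pi/4,\\
d(\cdot,v)&\text{for }\alpha\ge3\pi/4,\\
\smin\big(d(\cdot,v),d(\cdot,v')\big)&\text{along an edge $vv'$ of $\G^0$ not in $\G$}.
\end{cases}
\]
Two adjacent triangles lie in a common parallel set, where their union is isometrically embedded up to a bounded additive error. So for $\alpha\le\pi/2$ we have $d(\cdot,e)=\rho T\mathsf d_\G+O(1)$. We also have $d(\cdot,e)\le d(\cdot,v)$ and $0.97<1.05\cos(\pi/8)<0.971$. Consecutive formulas therefore agree near each dividing value of $\alpha$, with a margin of at least $0.007\rho T$.

Each function $d(\cdot,e)$, $1.05\beta$ and $d(\cdot,v)$ is convex. Add $10^{-3}\rho T^{-1}d(\cdot,o)^2$ to each, where $o$ is the midpoint of $e$ for the first and $o=v$ for the others. The formulas still agree. Divide by $\rho T$ and smooth by convolution.

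Extend the result to a smooth function $F_\G$ near $N$. We alter it only where $\mathsf d_\G\le1/3$, with values in $[0,2/5]$, and where $\mathsf d_{\G^0}\ge8.5$, with values above $8$. The function $F_\G$ has these properties:
\begin{enumerate}
\item[(a)] $|F_\G-\mathsf d_\G|\le1/2$ wherever one of the two is at most $7$.
\item[(b)] On $\{F_\G\ge\frac12,\ \mathsf d_{\G^0}\le8\}\subset\mathcal D$, we have $|dF_\G|\le C/T$ and $\Hess F_\G\ge cT^{-2}$ on a hyperplane. Where also $F_\G\le7$, this bound holds on the whole tangent space.
\end{enumerate}

\textbf{Step 6: conclusion.} Fix $T$ large. Apply Lemma \ref{l:kick}, invariantly under $R$, and put $N_1=N_\ep$. By \eqref{e:almost} we may take $\mu\le CT^{-2}$ on $\{d_0\ge3r\}$. The Hessians in (b) then change by $O(T^{-3})+o(1)$, so (b) persists. The lower bound for $\Hess U$ in that lemma gives (1).

Let $\varrho:N_1\to[1,10]$ be a convex function of the distance to the boundary. We take it equal to $1$ off a thin collar, strictly convex where $\varrho>1$, and equal to $10$ on $\partial N_1$. Put
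\[
\tau^-=\smax(F_{\G^-},\varrho),\qquad\tau^0=\smax(F_{\G^0},\varrho).
\]
Add a small constant to $\tau^-$, if necessary, so that $2$ is a regular value. Properties (2) and (4), and the inclusions in (3), follow from (a) and (b).

By (a) and (G1), the set $C^+\cap C^-$ lies within $O(\rho T)$ of the embedded segment $e_*$. Since $\rho$ is small, the components of its preimage in $\widetilde N_1$ are bounded. Complete geodesics in the CAT(0) space $\widetilde N_1$ are unbounded, which completes the proof of (3).
\end{proof}

\section{Proof of the main results}\label{s:proof}

Let $g$ be the metric of $N_1$, which extends slightly beyond the boundary. We work in the mapping torus
\[
(N_1\times\R)/\big((p,t+1)\sim(Rp,t)\big).
\]
It contains $K'=(K\times\{0\})\cup(\G^-\times[0,1])$. We first curve the product metric near $t=0$, away from the graphs. Then we cut out a domain with two-convex boundary.

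\subsection{The metric near the slice}
Let $\phi$ be a smooth function of $\tau^0$ that vanishes for $\tau^0\le4$ and has positive first and second derivatives for $\tau^0>4$. Then $\Hess\phi>0$ on $\{4<\tau^0\le6\}$. Choose a smooth function $\eta\ge0$, vanishing on $\{\tau^0\le5\}$, such that $Q=\Hess\phi+\eta g$ is positive definite on $\{\tau^0>4\}$. Put
\[
\hat g=(1+\lambda t^2\eta)\,g+dt^2-2\lambda t\,d\phi\,dt .
\]
This is the product metric where $\tau^0\le4$. The slice $t=0$ is totally geodesic, since $t\mapsto-t$ is an isometry.

\begin{lem}\label{l:slab}
For large $\lambda$ and then small $|t|$, the metric $\hat g$ is nonpositively curved. It is negatively curved where $\tau^0>4$ and $t\ne0$. For $t\neq0$, the function $|t|$ is convex on $\{\tau^0\le5\}$, and its level sets are strictly convex on $\{\tau^0\ge5\}$.
\end{lem}

\begin{proof}
Put $\psi=\lambda t^2/2$. On $\{\tau^0\le5\}$, the metric $\hat g$ is induced on the graph of $(\phi,\psi)$ in the product of $N_1\times\R$ with the Lorentzian plane $(\R^2,-2\,dy_1dy_2)$. The second fundamental form of the graph is
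\[
\Hess\phi\,\partial_1^\perp+\Hess\psi\,\partial_2^\perp .
\]
Put $p=|d\phi|^2$ and $q=|d\psi|^2$, with norms and Hessians taken in the product metric. For small $t$ we have $pq<1$. The Gram matrix of the normal components $\partial_1^\perp,\partial_2^\perp$ is
\[
\begin{pmatrix}p&-1\\-1&q\end{pmatrix}^{-1}=-\frac1{1-pq}\begin{pmatrix}q&1\\1&p\end{pmatrix}.
\]
By the Gauss equation, the curvature tensor of $\hat g$ on a 2-plane is that of the product metric minus
\[
\frac{q\det\Hess\phi+\Hess\phi\wedge\Hess\psi}{1-pq},
\]
evaluated on that plane. This term is nonnegative. It is positive if $t\ne0$ and $\tau^0>4$. The same second fundamental form gives
\[
\Hess_{\hat g}t=\frac{\lambda t}{1-pq}\big(\Hess\phi+p\Hess\psi\big),
\]
which proves the convexity of $|t|$ on this region.

On the compact set $\{\tau^0\ge5\}$ we have $Q\ge\kappa g$ for some $\kappa>0$. The unit normal to a slice is $\partial_t+\lambda t\nabla\phi+O(t^2)$. So the slice has second fundamental form $\lambda tQ+O(t^3)$, which gives the strict convexity.

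In Fermi coordinates about $t=0$ we thus have $\hat g=ds^2+g+\lambda s^2Q+O(s^4)$. Let $V,W$ be $g$-orthonormal, and let $s$ be small depending on $\lambda$. Then \eqref{e:curv} gives
\[
\mathsf T\le(C\lambda-\kappa^2\lambda^2)s^2,\qquad|\mathsf M|\le C\lambda|s|,\qquad\mathsf N\le-\kappa\lambda/2,
\]
with $C$ independent of $\lambda$. For large $\lambda$ and $s\ne0$, the corresponding form is negative definite.
\end{proof}

\subsection{The domain}
Choose $0<\delta'\ll\delta\ll1$. Let $N_2$ be the union of the \emph{slab}
\[
\{(p,t):\ p\in N_1,\ -\delta+\delta'\tau^+(p)\le t\le\delta-\delta'\tau^-(p)\}
\]
and the \emph{column} $C^-\times[0,1]$, with corners rounded. The column meets the bottom of the slab over $C^+=RC^-$. We use $\hat g$ near the slab and the product metric near the column. The two agree on the overlap, because $C^\pm\subset\{\tau^0<4\}$.

\begin{lem}\label{l:N2}
The boundary of $N_2$ is two-convex and connected, and $\pi_1\partial N_2\cong\pi_1N_2$. There is no totally geodesic isometric immersion $\R^2\to N_2$.
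\end{lem}

\begin{proof}
The boundary has dimension $2n$, so we need $2n-1$ positive principal curvatures. On the side of the column, they come from the strict convexity of $\partial C^-$. On the side of the slab, they come from the strict convexity of $\partial N_1$, by continuity from the totally geodesic slice.

The top is a level set of $t+\delta'\tau^-$, over $\{\tau^-\ge2\}$. Where $\tau^0\ge5$ it is strictly convex, by Lemma \ref{l:slab} and the choice $\delta'\ll\delta$. Where $\tau^0\le5$, the Hessian of $t$ is nonnegative. There the Hessian of $\tau^-$ has $2n-1$ positive eigenvalues on the tangent space of the top, by Proposition \ref{p:thick}(4) and continuity from the slice. The bottom is treated in the same way.

At the reflex corners over $\partial C^\pm$, the metric is a product and $\tau^\pm$ is strictly convex. At the corners over $\partial N_1$, the top and bottom are strictly convex and the corner is almost horizontal. So Remark \ref{r:corner} applies to all corners, and $\partial N_2$ is two-convex.

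Both $N_1$ and $C^-$ carry convex functions whose gradients point outward along the boundary. Add a small multiple of $U$ and perturb. By Proposition \ref{p:thick}(1), we obtain Morse functions with all indices at most $2$. So $N_2$, which is $N_1\times[-1,1]$ with $C^-\times[0,1]$ attached along its ends, has handles of index at most $3$. Dually, it is built from its boundary with handles of index at least $2n-2\ge3$. This proves the topological claims.

Suppose there were an immersed flat plane. If an open subset of it lay in the totally geodesic slice $t=0$, then all of it would. That is impossible, since $\pi_1N_1=\Gamma$ is hyperbolic. By Lemma \ref{l:slab}, the plane therefore lies in the closed set where the metric is the product metric.

Lift the plane to $N_1\times\R$. Its projection to $N_1$ is an affine map, which cannot have rank $2$ because $N_1$ has no flat plane. So the plane is $\gamma\times\R$ for a complete geodesic $\gamma$ of $N_1$. Looking at the heights $t=\pm1/2$, we see that $\gamma$ lies in $C^-\cap C^+$. This contradicts Proposition \ref{p:thick}(3).
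\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{l:kick}, adding a negatively curved collar to $N_2$ makes its boundary strictly convex. By Lemma \ref{l:N2} the result has no flat plane. So $\pi_1\partial N_2\cong\pi_1N_2$ is torsion-free and hyperbolic. Its Whitehead group vanishes by \cite{BLR}.

Apply Proposition \ref{p:close}, and let $M$ be a component containing a copy of $N_2$. It is closed and nonpositively curved, of dimension $2n+1$. An immersed flat plane in $M$ would lie in a copy of $N_2$, so there is none. Hence $\pi_1M$ is hyperbolic.

The slice $N_1\times\{0\}$ is totally geodesic and has convex boundary. Every nontrivial element of $\pi_1N_1=\Gamma$ is thus represented by a nonconstant geodesic loop of $M$. It follows that $\Gamma\to\pi_1M$ is injective. The vertical loop is a closed geodesic of $M$, so it is essential.

Let $M\to M'$ be a homotopy equivalence to a closed nonpositively curved manifold. Then $\dim M'=2n+1$, and Theorem \ref{t:rig} applies to the composition $K'\subset M\to M'$.
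\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and the Corollary]
No metric on $M$ is flat, because $\pi_1M$ is hyperbolic. So Theorem \ref{A} follows from Theorem \ref{B} and Lemma \ref{l:thermo}.

A totally flat geodesic is singular, and the Ricci curvature vanishes in its direction. A flat strip contains distinct geodesics that stay arbitrarily close for all time, so the flow is not expansive. For an analytic metric, a flat strip extends by analytic continuation to a flat plane, which cannot exist in $\widetilde M$.
\end{proof}

\begin{thebibliography}{BCFT18}

\bibitem[ABB93]{ABB} S. Alexander, I. D. Berg, and R. Bishop, \emph{Geometric curvature bounds in Riemannian manifolds with boundary}, Trans. Amer. Math. Soc. \textbf{339} (1993), 703--716.

\bibitem[AR94]{AR} N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms \textbf{5} (1994), 271--284.

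\bibitem[BBFS21]{BBFS} K. Burns, J. Buzzi, T. Fisher, and N. Sawyer, \emph{Phase transitions for the geodesic flow of a rank one surface with nonpositive curvature}, Dyn. Syst. \textbf{36} (2021), 527--535.

\bibitem[BCFT18]{BCFT} K. Burns, V. Climenhaga, T. Fisher, and D. J. Thompson, \emph{Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. \textbf{28} (2018), 1209--1259.

\bibitem[Bel13]{Bel} I. Belegradek, \emph{An assortment of negatively curved ends}, J. Topol. Anal. \textbf{5} (2013); arXiv:1212.3828.

\bibitem[BG14]{BG} K. Burns and K. Gelfert, \emph{Lyapunov spectrum for geodesic flows of rank 1 surfaces}, Discrete Contin. Dyn. Syst. \textbf{34} (2014), 1841--1872.

\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BLR08]{BLR} A. Bartels, W. L\"uck, and H. Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. \textbf{172} (2008), 29--70.

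\bibitem[CEG23]{CEG} D. Chen, A. Erchenko, and A. Gogolev, \emph{Riemannian Anosov extension and applications}, J. \'Ec. polytech. Math. \textbf{10} (2023).

\bibitem[CKP22]{CKP} D. Chen, L.-Y. Kao, and K. Park, \emph{Pressure gaps, geometric potentials, and nonpositively curved manifolds}, arXiv:2209.05719.

\bibitem[CLMT19]{CLMT} D. Constantine, J.-F. Lafont, D. B. McReynolds, and D. J. Thompson, \emph{Fat flats in rank one manifolds}, Michigan Math. J. \textbf{68} (2019), 251--275.

\bibitem[CS99]{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

\bibitem[Dem12]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DGS77]{DGS} P. Delsarte, J. M. Goethals, and J. J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem[Ebe72]{Eb72} P. Eberlein, \emph{Geodesic flow in certain manifolds without conjugate points}, Trans. Amer. Math. Soc. \textbf{167} (1972), 151--170.

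\bibitem[Ebe73]{Eb73} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. \textbf{8} (1973), 437--463.

\bibitem[EO73]{EO} P. Eberlein and B. O'Neill, \emph{Visibility manifolds}, Pacific J. Math. \textbf{46} (1973), 45--109.

\bibitem[FS20]{FS} K. Fujiwara and T. Shioya, \emph{Graph manifolds as ends of negatively curved Riemannian manifolds}, Geom. Topol. \textbf{24} (2020); arXiv:1903.07216.

\bibitem[Gar73]{Gar} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97} (1973), 375--423.

\bibitem[GW79]{GW} R. E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 47--84.

\bibitem[IN05]{IN} H. Izeki and S. Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata \textbf{114} (2005), 147--188.

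\bibitem[Ont20]{Ont} P. Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{131} (2020), 1--72.

\bibitem[Sch86]{Sch} V. Schroeder, \emph{Rigidity of nonpositively curved graphmanifolds}, Math. Ann. \textbf{274} (1986), 19--26.

\bibitem[Tro12]{Tr} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem[Wan98]{Wang} M.-T. Wang, \emph{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. \textbf{50} (1998), 249--267.

\bibitem[Zuk96]{Zuk} A. \.Zuk, \emph{La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{323} (1996), 453--458.

\end{thebibliography}
\end{document}
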